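# Effective illumination on translation surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a light source on a translation surface of genus $g$ leaves at most $2^{1400g}$ points dark. We also show that, for large $T$, the set not yet lit at time $T$ is covered by that many balls of radius $O(1/T)$, and that the rate $1/T$ is optimal. The proofs use a superharmonic energy on the Teichmüller disc and do not use the classification of orbit closures.

## 1. Introduction

Let $X$ be a compact connected translation surface of genus $g$ and area $1$. Let $\Sigma\subset X$ be a finite set containing all cone points, and let $p\in\Sigma$ be a light source. The total angle at $\Sigma$ is $2\pi m$, where
$$m=2g-2+|\Sigma|.$$
A *trajectory* is a straight segment of positive length whose interior avoids $\Sigma$. It is a *saddle connection* if both ends lie in $\Sigma$. We write $\operatorname{sys}(X,\Sigma)$ for the length of a shortest saddle connection.

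A point $q$ is *dark* if no trajectory goes from $p$ to $q$. A regular source can always be added to $\Sigma$. This raises $m$ by one and can only enlarge the dark set.

### Previous results

Hubert, Schmoll and Troubetzkoy [HST] proved that the dark set is finite on Veech surfaces and at most countable on prelattice surfaces. Lelièvre, Monteil and Weiss [LMW] proved that it is finite on every translation surface, and described the set of mutually dark pairs. Apisa and Wright [AW] proved the corresponding finiteness theorem for finite blocking on surfaces that are not torus covers. Wolecki [W] showed that a rational polygon has only finitely many mutually dark pairs.

The results of [LMW, AW, W] rest on the theorems of Eskin–Mirzakhani [EMi] and Eskin–Mirzakhani–Mohammadi [EMM]. They give no explicit bound on the number of dark points and no rate of illumination. Explicit answers are known for special families, for example in [ASZ]. The examples in [HST] and [dWT] exhibit a number of dark points that is linear in the genus or in the number of sides.

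### New results

**Theorem 1.** *At most $2^{350m}$ points of $X$ are dark. The same bound holds if $p$ emits light only in an arbitrarily narrow open sector of directions.*

If $\Sigma$ consists of $p$ and the cone points, then $m\le 4g-3$, so at most $2^{1400g}$ points are dark.

A simply connected $k$-gon with angles in $\frac{\pi}{d}\mathbb Z$ unfolds to a surface made of at most $2d$ copies of it. Marking the vertices and one lift of the source gives $m\le d(k-2)+1$. So a source in such a polygon leaves at most $2^{350dk}$ points dark, whatever the side lengths.

**Theorem 2.** *For every $m$ there is a constant $K=K(m)$ with the following property. If $T\ge K/\operatorname{sys}(X,\Sigma)$, then outside at most $2^{350m}$ balls of radius $K/T$, every point is the endpoint of at least $T^2/K$ trajectories from $p$ of length at most $T$.*

The order $T^2$ is optimal, since the mean number of such trajectories over all endpoints is at most $\pi mT^2$. The next theorem shows that the radius has the optimal order too, and that no linear bound is possible in Theorem 1.

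**Theorem 3.**

*(a) There are $X$, $p$ and $c>0$ such that, for all large $T$, some ball of radius $c/T$ meets no trajectory from $p$ of length at most $T$.*

*(b) For every even $n\ge2$ there is a surface of genus $g=n^2/2+1$ with a source that leaves at least $n(n-1)(2n-1)/3\sim\frac23(2g)^{3/2}$ points dark.*

We do not know the true growth rate between $g^{3/2}$ and exponential. The numerical constants have not been optimized.

### Method

Suppose that $N$ points are dark. Put a unit charge on a disc of tiny radius $\eta$ about each, and consider the $H^{-1}$ energy of this charge as the flat metric varies over the Teichmüller disc.

The energy is nonnegative and superharmonic, and initially it is $O(N\log(1/\eta))$. For a time of order $\log(1/\eta)$, the charge avoids a disc near $p$. Whenever the surface has no short saddle connection, this hole forces the energy to decrease at a rate of order $N^2$. For large $N$ this is a contradiction.

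The argument in §3 uses the commutation identity from Forni [F1], and is in the spirit of his variational formulas for the Hodge norm [F2]. Section 4 is a version, with explicit constants, of the recurrence argument of Eskin and Masur [EMa], which uses the complexes of Kerckhoff, Masur and Smillie [KMS]. The principle that every large finite set can be spread out is analogous to Glasner's theorem on the circle [G].

Theorem 1 needs only standard flat geometry as input. Theorem 2 also uses the nondivergence theorem of Minsky and Weiss, stated in §6.

## 2. Preliminaries

We use three standard facts; see [MT] for background. Write $\operatorname{sys}=\operatorname{sys}(X,\Sigma)$.

- **(S1)** The open balls of radius $\operatorname{sys}/2$ about the points of $\Sigma$ are disjoint embedded cones. Hence $\pi m\operatorname{sys}^2/4\le1$, and $\operatorname{sys}\le 2$.
- **(S2)** A closed geodesic in $X\setminus\Sigma$ has length at least $\operatorname{sys}$. Hence an open ball of radius $r\le\operatorname{sys}/2$ that avoids $\Sigma$ is an embedded Euclidean disc.
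- **(S3)** Any family of saddle connections with disjoint interiors extends to a triangulation with vertex set $\Sigma$. Such a triangulation has $3m$ edges.

Let $\mathbb H$ be the space of positive definite symmetric $2\times2$ matrices of determinant $1$. Each $A\in\mathbb H$ defines a flat metric of area $1$ on $X$ by $|v|_A^2=v^{\mathsf T}Av$. Trajectories and the area measure do not depend on $A$. We write $\operatorname{sys}_A$ for the systole of $(X,\Sigma)$ in this metric. The original metric is $A=I$.

The space $\mathbb H$ is a hyperbolic plane of curvature $-1$. The unit speed geodesics through $I$ are $\exp(tS)=(\cosh t) I+(\sinh t) S$, where $S$ is symmetric and traceless with $S^2=I$. Composing the charts of $X$ with an element of $\mathrm{SL}_2(\mathbb R)$ acts on $\mathbb H$ by an isometry. In this way any $A$ can be moved to $I$.

Put $E=32$ and $t_0=2\log E$. Then
$$d(A,A')\le jt_0\quad\Longrightarrow\quad E^{-j}|v|_A\le|v|_{A'}\le E^j|v|_A. \tag{1}$$

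Let $Mf(A)$ be the mean of $f$ over the circle of radius $t_0$ about $A$. Define probability measures $\nu_j$ by $\int f\,d\nu_j=M^jf(I)$. Each $\nu_j$ is invariant under rotation about $I$ and is supported within distance $jt_0$ of $I$.

For $v\neq0$, the function $f_v(A)=1/|v|_A$ satisfies
$$Mf_v\le f_v/4. \tag{2}$$
Indeed, the ratio $Mf_v/f_v$ equals
$$\frac2\pi\int_0^{\pi/2}\frac{d\theta}{\sqrt{E^2\sin^2\theta+E^{-2}\cos^2\theta}}\le\int_0^1\min\Big(E,\frac1{Ex}\Big)dx=\frac{1+2\log E}{E}<\frac14 .$$

Throughout the paper we fix
$$s=2^{5-57m},\qquad N=2^{342m}.$$
Note that $N\ge 2^{11}s^{-6}$.

## 3. A superharmonic energy

Let $H^1$ be the completion of $C_c^\infty(X\setminus\Sigma)$ for the inner product
$$\langle u,w\rangle=\int (uw+\nabla u\cdot\nabla w).$$
We write $\|\cdot\|$ for its norm, also for $\mathbb R^2$-valued functions. A logarithmic cutoff at $\Sigma$ shows that $H^1$ contains all Lipschitz functions on $X$. By density, all $u,w\in H^1$ satisfy
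$$\int w\,\nabla u=-\int u\,\nabla w,\qquad \int\partial_xu\,\partial_yw=\int\partial_yu\,\partial_xw. \tag{3}$$

Fix $\mu\in L^2(X)$ and define
$$\Phi(A)=\sup_{w\in H^1}\int\big(2\mu w-w^2-A^{-1}\nabla w\cdot\nabla w\big)\ \ge 0 .$$
Let $u\in H^1$ be the solution of $\langle u,w\rangle=\int\mu w$ for all $w\in H^1$. The symbol $\Delta$ always denotes the Laplacian of $\mathbb H$.

**Lemma 4.** *The function $\Phi$ is smooth and $\Delta\Phi\le0$. If $Q=-\frac12\Delta\Phi(I)$, then*
$$\Big|\int\nabla u\cdot V\Big|\le\sqrt Q\,\|V\|\qquad\text{for all }V\in H^1\times H^1. \tag{4}$$

*Proof.* For a symmetric matrix $S$, define a bounded self-adjoint operator $R_S$ on $H^1$ by $\langle R_Sf,w\rangle=\int S\nabla f\cdot\nabla w$. Then
$$\Phi(A)=\big\langle u,(1+R_{A^{-1}-I})^{-1}u\big\rangle,$$
so $\Phi$ is smooth. It suffices to compute its Laplacian at $I$.

Along a unit speed geodesic, the Neumann series gives
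$$\frac{d^2}{dt^2}\Big|_{t=0}\Phi(\exp tS)=2\|R_Su\|^2-\int|\nabla u|^2 .$$
Take the orthogonal directions $S_1=\begin{pmatrix}1&0\\0&-1\end{pmatrix}$ and $S_2=\begin{pmatrix}0&1\\1&0\end{pmatrix}$. Put $h_i=R_{S_i}u$ and $h=(h_1,h_2)$. Adding the two second derivatives gives
$$Q=\int|\nabla u|^2-\|h\|^2 .$$

Let
$$W=S_1\nabla h_1+S_2\nabla h_2=(\partial_xh_1+\partial_yh_2,\ \partial_xh_2-\partial_yh_1).$$
By the definition of $h$, we have $\|h\|^2=\int\nabla u\cdot W$. By (3), we have $\int|W|^2=\int|\nabla h|^2$. Therefore
$$Q=\int|\nabla u-W|^2+\int|h|^2\ \ge0. \tag{5}$$

Given $V$, put $V^*=(\partial_xV_1-\partial_yV_2,\ \partial_yV_1+\partial_xV_2)$. By (3), $\int|V^*|^2=\int|\nabla V|^2$ and
$$\int\nabla u\cdot V=\int(\nabla u-W)\cdot V-\int h\cdot V^* .$$
Cauchy–Schwarz and (5) now give (4). ∎

**Lemma 5.** *Let $\int\mu=N$ and $\operatorname{sys}_A\ge100s$. Suppose that, in the metric $A$, the function $\mu$ vanishes on the open disc of radius $s$ about a point $y_0$ at distance at least $2s$ from $\Sigma$. Then*
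$$-\Delta\Phi(A)\ge2^{-9}s^6N^2 .$$

*Proof.* We may assume $A=I$. Let $r$ be the distance to $\Sigma$, and let $Y=\{r\ge2s\}$. On the plane put
$$\psi(z)=\frac3{\pi s^2}\Big(1-\frac{|z|^2}{s^2}\Big)_+^2 .$$
Then $\int\psi=1$, $|\psi|\le s^{-2}$, $|\nabla\psi|\le2s^{-3}$ and $|\nabla^2\psi|\le8s^{-4}$.

For $y\in Y$, let $\psi_y$ be the copy of $\psi$ on $X$ centred at $y$, which exists by (S2). It satisfies
$$\|\psi_y\|\le5s^{-2},\qquad\|\nabla\psi_y\|\le17s^{-3}.$$
Put $\bar u(y)=\int u\psi_y$.

*Step 1: the value at $y_0$.* We have $\langle u,\psi_{y_0}\rangle=\int\mu\psi_{y_0}=0$. Thus $\bar u(y_0)=-\int\nabla u\cdot\nabla\psi_{y_0}$, and (4) gives $|\bar u(y_0)|\le17s^{-3}\sqrt Q$.

*Step 2: the values on $Y$.* The derivative of $\bar u$ in a unit direction $e$ is $\int\nabla u\cdot e\,\psi_y$. By (4), $|\nabla\bar u|\le5s^{-2}\sqrt Q$ on $Y$.

Any two points of $Y$ are joined in $Y$ by a path of length at most $2/s$. To see this, note that every ball of radius $3s$ contains a Euclidean disc of radius $s$. Packing such balls along a shortest path gives $\operatorname{diam}X\le6/(\pi s)$. Detours along the circles $\{r=2s\}$ add at most $4\pi ms$, which is at most $1/(625s)$ by (S1).

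Together with Step 1, this gives
$$|\bar u|\le27s^{-3}\sqrt Q\quad\text{on }Y. \tag{6}$$

*Step 3: the total mass.* Let $\kappa$ be $0$ where $r<2s$, be $4/3$ where $2s\le r<4s$, and be $1$ elsewhere. Then $1-\kappa$ has integral zero on each cone, so $\int\kappa=1$. Put
$$k=\int_Y\kappa(y)\psi_y\,dy .$$
We have $0\le k\le4/3$, and $k=1$ where $r\ge5s$. On each cone, $k$ is the same function of $r$ as the planar convolution $\kappa*\psi$. Convolution with $\psi$ preserves the integral of $1-\kappa$, so $\int_0^{5s}(1-k(t))\,t\,dt=0$.

Define $V=v(r)\partial_r$ on $\{r\le5s\}$ and $V=0$ elsewhere, where
$$v(r)=\frac1r\int_0^r(1-k(t))\,t\,dt .$$
This field is Lipschitz and $\operatorname{div}V=1-k$. Since $|v|\le r/2$ and $|v'|\le3/2$, we have $\|V\|\le2$.

Now $N=\langle u,1\rangle=\int u$. By (4) and (6),
$$N=\int_Y\kappa\bar u-\int\nabla u\cdot V\le(27s^{-3}+2)\sqrt Q\le32s^{-3}\sqrt Q .$$
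Since $-\Delta\Phi(I)=2Q$, the lemma follows. ∎

## 4. Recurrence with explicit constants

**Proposition 6.** *If $j\ge0$ and $2^{j}\operatorname{sys}_I\ge1$, then $\nu_j\{A:\operatorname{sys}_A\ge2^{12}s\}\ge3/4$.*

A *system* $\mathcal K$ is a nonempty family of saddle connections with disjoint interiors, called its *edges*. Its *faces* are the components of the complement of $\Sigma$ and the edges. A face is *triangular* if it is the image of an open Euclidean triangle under a local translation that sends the three sides to edges.

The *support* of $\mathcal K$ is the union of its closed edges and its triangular faces. A *boundary edge* is an edge adjacent to a non-triangular face. The boundary edges are exactly the saddle connections contained in the frontier of the support. So they depend only on the support, and they exist if the support is not $X$. None of these notions depends on $A$.

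**Lemma 7.** *Fix a metric $A$. Suppose that all boundary edges of $\mathcal K$ have length at most $b$, and that a non-triangular face $\Omega$ meets a saddle connection $\gamma$ of length at most $b$. Then some saddle connection of length at most $3b$ has its interior in $\Omega$.*

*Proof.* Call a straight segment a *chord* if its interior lies in $\Omega$ and its endpoints do not. A component of $\gamma\cap\Omega$ gives a chord of length at most $b$.

We use the following sweep. Let $\beta$ be a chord from $y$ to an interior point $x$ of an edge $e$. Then $e$ is a boundary edge. Keep $y$ fixed and slide $x$ along $e$ in one direction. Stop when the segment first contains a point of $\Sigma$ other than at its start. This happens at the latest at the end of $e$. Call the part of this last segment from $y$ to the first such point a *terminal segment*. Its length is at most $|\beta|+b$.

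The sweep fills an immersed triangle with no point of $\Sigma$ in its interior. No edge meets that interior, since such an edge would have to meet the interior of $\beta$ or cross $e$. So the interior of the triangle lies in $\Omega$, and the terminal segment is either a chord or contained in an edge. Sliding in both directions gives two terminal segments. They form an angle strictly between $0$ and $\pi$ at $y$, and near $y$ the sector between them lies in $\Omega$.

Suppose that neither end of our initial chord is in $\Sigma$. Then $y$ is interior to an edge, and at most one of the two terminal segments lies in that edge. The other is a chord. So in all cases there is a chord of length at most $2b$ starting at a point $y\in\Sigma$.

If its other end is in $\Sigma$, we are done. If not, sweep again. The two terminal segments are saddle connections of length at most $3b$, and we are done if either is a chord. Otherwise they are boundary edges $e_1,e_2$ forming a corner of $\Omega$ of angle less than $\pi$ at $y$.

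Take the planar triangle spanned by $e_1$ and $e_2$, scaled about $y$ by a factor $t\le1$. Choose the largest $t$ for which its interior develops into $X\setminus\Sigma$. No edge meets this interior, since it would have to cross $e_1$ or $e_2$, or end at $y$ inside the corner.

If the open side opposite $y$ contains a point of $\Sigma$, the segment from $y$ to that point is the required saddle connection. Otherwise $t=1$, and that side is a saddle connection of length at most $2b$ that no edge crosses. It is not itself an edge, because $\Omega$ is not triangular. So its interior lies in $\Omega$. ∎

*Proof of Proposition 6.* For $1\le k\le3m$ put $a_k=2^{k-3m-1}$. Call a system *$k$-small* if it has at least $k$ edges and its support has area at most $a_k$. Let $b_A(\mathcal K)$ be the greatest $A$-length of a boundary edge, and put
$$\alpha_k(A)=\max\{1/b_A(\mathcal K):\mathcal K\text{ is }k\text{-small}\},$$
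with $\alpha_k=0$ if there is no such system. The maximum exists because the lengths of saddle connections form a discrete set. By (1), $\alpha_k$ is continuous.

We have $\alpha_k(A)\le\alpha_1(A)=1/\operatorname{sys}_A$, and $\alpha_{3m}=0$ by (S3). We claim that for $k<3m$,
$$M\alpha_k\le\tfrac14\alpha_k+3E^3\alpha_{k+1}+E^3a_k^{-1/2}. \tag{7}$$

We may assume $\alpha_k(A)>0$. Let $\mathcal K$ attain the maximum at $A$, and put $b=E^2b_A(\mathcal K)$. By (1), a system $\mathcal K'$ that attains the maximum at distance $t_0$ from $A$ satisfies $b_A(\mathcal K')\le b$.

Suppose first that all $k$-small systems with $b_A\le b$ have the same support. Let $e$ be an $A$-longest boundary edge of $\mathcal K$. Then $\alpha_k(A')\le1/|e|_{A'}$ on the circle of radius $t_0$ about $A$, and (2) gives (7).

Suppose next that $b^2>a_k$. Then $M\alpha_k(A)\le E\alpha_k(A)=E^3/b\le E^3a_k^{-1/2}$, which gives (7).

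In the remaining case $b^2\le a_k$, and there are $k$-small systems $\mathcal K_1,\mathcal K_2$ with $b_A\le b$ whose supports satisfy $P_2\not\subset P_1$. Some non-triangular face $\Omega$ of $\mathcal K_1$ then meets $P_2$. There are two possibilities.

- If $\Omega\subset P_2$, add edges to $\mathcal K_1$ to triangulate $\Omega$. This adds at least one edge and no boundary edge. The new support lies in $P_1\cup P_2$.
- Otherwise the connected set $\Omega$ meets a boundary edge of $\mathcal K_2$. Add to $\mathcal K_1$ the saddle connection given by Lemma 7. This creates at most two triangular faces. Each has two sides that were boundary edges of $\mathcal K_1$, so the area of the support grows by at most $b^2\le a_k$.

Either way we obtain a $(k+1)$-small system with $b_A\le3b$. Hence $M\alpha_k(A)\le E^3/b\le3E^3\alpha_{k+1}(A)$. This proves (7).

Now let $f=\sum_{k=1}^{3m-1}2^{19(k-1)}\alpha_k$. Since $E^3=2^{15}$ and $3E^3\le2^{17}$, summing (7) gives
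$$Mf\le\tfrac12f+2^{57m-21}.$$
Also $f(I)\le2^{57m-37}/\operatorname{sys}_I$. For $j$ as in the statement, it follows that
$$\int\frac{d\nu_j(A)}{\operatorname{sys}_A}\le M^jf(I)\le2^{-j}f(I)+2^{57m-20}\le2^{57m-19}.$$
Since $2^{12}s=2^{17-57m}$, Markov's inequality finishes the proof. ∎

## 5. Proof of Theorem 1

Let $\mathcal C=\{(x,y):y>|x|\}$. Fix a sector of directions at $p$ that projects bijectively to the directions of $\mathcal C$, and call it the *beam*. For $0<\delta\le1$ put
$$n=\lfloor4\delta^{-2}\rfloor+7m+1,\qquad T_0(m,\delta)=E^n .$$

**Proposition 8.** *Let $D\subset X\setminus\Sigma$ consist of $N$ points, with $\operatorname{sys}(X,\Sigma\cup D)\ge\delta$. Then some trajectory of length at most $T_0(m,\delta)$ leaves $p$ in the beam and ends in $D$.*

*Proof.* Suppose not. For $r\le\rho:=\delta/2$ put
$$\mu_r=\frac1{\pi r^2}\sum_{q\in D}\mathbf 1_{B(q,r)},$$
using the original metric. By (S1) for $\Sigma\cup D$, these balls are disjoint Euclidean discs. Let $\eta=E^{-n}s$, which is less than $\rho$. Let $\Phi$ be the energy of $\mu=\mu_\eta$.

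*Step 1: the initial energy.* We have $\mu_\eta-\mu_\rho=\operatorname{div}J$, where $J$ is a Lipschitz field that is radial on each $B(q,\rho)$ and zero elsewhere. At distance $r$ from $q$ it satisfies $|J|\le\frac1{2\pi}\min(r/\eta^2,1/r)$. Since $\int\mu w=\int(\mu_\rho w-J\cdot\nabla w)$, completing squares gives
$$\Phi(I)\le\int\mu_\rho^2+\int|J|^2\le\frac{4N}{\pi\delta^2}+\frac N{2\pi}\Big(\frac14+\log\frac\rho\eta\Big)\le N(2\delta^{-2}+7m+n). \tag{8}$$

*Step 2: the hole.* Let $\mathbb H^+=\{A:A_{11}\ge A_{22}\}$. This is a closed half-plane bounded by a geodesic through $I$. It consists of the metrics in which $\mathcal C$ has angle at least $\pi/2$.

Suppose that
$$A'\in\mathbb H^+,\qquad d(I,A')\le nt_0,\qquad \operatorname{sys}_{A'}\ge100s,$$
and work in the metric $A'$. Let $y_0$ be the point at distance $4s$ from $p$ on the bisector of the beam. Each point of the open disc of radius $2s$ about $y_0$ is reached by a trajectory in the beam of $A'$-length at most $6s\le1$. By (1), its original length is at most $E^n$. So this disc contains no point of $D$.

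By (1) again, the support of $\mu$ lies within $A'$-distance $E^n\eta=s$ of $D$. Hence $\mu$ vanishes on the open disc of radius $s$ about $y_0$. Lemma 5 gives
$$-\Delta\Phi(A')\ge2^{-9}s^6N^2. \tag{9}$$

*Step 3: the loss of energy.* Let $n_0=\lceil\log_2(1/\delta)\rceil$, so that $n_0\le\delta^{-2}$. Take $n_0\le j<n$. Call $A\in\operatorname{supp}\nu_j$ *good* if $A\in\mathbb H^+$ and $\operatorname{sys}_A\ge2^{12}s$.

Rotation invariance gives $\nu_j(\mathbb H^+)\ge1/2$. Since $\operatorname{sys}_I\ge\delta$, Proposition 6 shows that the good points have $\nu_j$-measure at least $1/4$.

Let $A$ be good and $t\le t_0$. On the circle of radius $t$ about $A$ we have $\operatorname{sys}_{A'}\ge2^7s$ and $d(I,A')\le nt_0$. At least half of this circle lies in $\mathbb H^+$. By (9) and Lemma 4, the mean of $-\Delta\Phi$ over the circle is at least $c:=2^{-10}s^6N^2$.

The circle mean $\varphi(t)$ of $\Phi$ therefore satisfies $(\varphi'\sinh t)'\le-c\sinh t$. Integrating twice,
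$$\Phi(A)-M\Phi(A)\ge2c\log\cosh(t_0/2)\ge4c .$$
At all other points $\Phi-M\Phi\ge0$, because $\Phi$ is superharmonic. Hence
$$M^j\Phi(I)-M^{j+1}\Phi(I)\ge c\ge2N\qquad(n_0\le j<n).$$

Summing, and using $M^{n_0}\Phi\le\Phi$ and $\Phi\ge0$, we get $\Phi(I)\ge2N(n-n_0)$. With (8) this gives $n\le4\delta^{-2}+7m$, contrary to the choice of $n$. ∎

*Proof of Theorem 1.* Shrink the given sector and apply an element of $\mathrm{SL}_2(\mathbb R)$, so that the sector becomes the beam. Every set of $N$ points of $X\setminus\Sigma$ satisfies the hypothesis of Proposition 8 for some $\delta$, so it contains a lit point. Thus fewer than $N+|\Sigma|\le2^{342m}+m\le2^{350m}$ points are dark. ∎

## 6. Proof of Theorem 2

Write $U_t=\begin{pmatrix}1&t\\0&1\end{pmatrix}$. We use the following result [MW, Theorem 6.3]; see also [BSW, Theorem 10.3].

**Theorem (Minsky–Weiss).** *For each stratum of unit area translation surfaces, with marked points allowed, there are $C,\alpha,\rho_0>0$ with the following property. Let $Z$ lie in the stratum, let $J$ be a bounded interval, and let $0<\varepsilon<\rho\le\rho_0$. Suppose that each saddle connection has length at least $\rho$ on $U_tZ$ for some $t\in J$. Then*
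$$|\{t\in J:\operatorname{sys}(U_tZ)<\varepsilon\}|\le C(\varepsilon/\rho)^\alpha|J| .$$

There are finitely many strata of total angle $2\pi(m+N)$. Choose $0<\varepsilon<\rho\le1$, depending only on $m$, so that $\rho\le\rho_0$ and $C(\varepsilon/\rho)^\alpha\le1/2$ for all of them. Put
$$T_0=T_0(m,\varepsilon),\qquad K=32NT_0^3/\varepsilon .$$

Given $T\ge K/\operatorname{sys}(X,\Sigma)$, put $\delta=K/T$ and $L=T/(2T_0)$. Then $\delta\le\operatorname{sys}(X,\Sigma)\le2$ and $L\delta\ge3$. In particular $L\ge1$.

Call $q$ *dim* if fewer than $T^2/K$ trajectories of length at most $T$ go from $p$ to $q$. Suppose that $D$ is a set of $N$ dim points, at distance at least $\delta$ from each other and from $\Sigma$. By (S2), $\operatorname{sys}(X,\Sigma\cup D)\ge\delta$.

Let $Z$ be the image of $(X,\Sigma\cup D)$ under $\operatorname{diag}(L,1/L)$, and let $J=[0,L^2]$. A segment with holonomy $v=(x,y)$ on $X$ has holonomy
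$$w_t=(Lx+ty/L,\ y/L)$$
on $U_tZ$. Its first coordinate is $Lx$ at $t=0$ and $L(x+y)$ at $t=L^2$. One of these has absolute value at least $L|v|/3$, which is at least $1$ for a saddle connection. By Minsky–Weiss, $\operatorname{sys}(U_tZ)\ge\varepsilon$ on a subset of $J$ of measure at least $L^2/2$.

For each such $t$, Proposition 8 gives a trajectory from $p$ to $D$ with
$$w_t\in\mathcal C,\qquad\varepsilon\le|w_t|\le T_0 .$$
Its holonomy on $X$ is $v=U_{-t/L^2}\operatorname{diag}(1/L,L)\,w_t$. So its length on $X$ is at most $2LT_0=T$.

The conditions on $w_t$ imply $y/L\ge\varepsilon/2$ and $|Lx+ty/L|\le T_0$. Thus a single trajectory can serve only for $t$ in an interval of length at most $4T_0/\varepsilon$. The number of distinct trajectories obtained is therefore at least
$$\frac{\varepsilon L^2}{8T_0}=\frac{NT^2}{K}.$$
This is impossible, since all $N$ points of $D$ are dim.

Consequently, a maximal set of dim points at distance at least $\delta$ from each other and from $\Sigma$ has fewer than $N$ elements. The balls of radius $\delta=K/T$ about these points and the points of $\Sigma$ cover all dim points. ∎

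## 7. Proof of Theorem 3

Both examples are branched covers of $\mathbb T=\mathbb R^2/\mathbb Z^2$. We do not normalize their area, since rescaling changes only the constant $c$. They develop the covering examples of [HST, §8] and [LMW, §6]. Blocking a segment at its midpoint appears in [HST], and blocking it at another rational fraction of its length appears in [LMW].

**(a)** Let $G=\langle a,b\rangle$ be the nonabelian group of order $27$ and exponent $3$. Its element $z=[a,b]$ is central and nontrivial. Let $X\to\mathbb T$ be the normal $G$-cover, branched over $0$, whose monodromy sends the standard generators to $a$ and $b$. Let $p$ lie over $\bar p=(\frac12,\frac12)$, and put $q=zp$.

Let $T\ge1$. Suppose that a trajectory from $p$ of length at most $T$ ends within $1/(10T)$ of $q$. Join its end to $q$ by the short segment, and project to a loop $\ell$ in $\mathbb T\setminus\{0\}$. This loop has monodromy $z$.

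Since $z$ is trivial in $G^{\mathrm{ab}}=(\mathbb Z/3)^2$, the homology class $w$ of $\ell$ lies in $3\mathbb Z^2$. The trajectory has holonomy $w+e$ with $|e|\le1/(10T)$. We have $w\ne0$, since otherwise $\ell$ would retrace itself and be trivial. Also $|w|\le2T$, so $|\det(e,w)|<1/2$.

The function $f(\xi)=\det(\xi-\bar p,w)$ takes values in $\frac12\mathbb Z$ on $\mathbb Z^2$.

- If $\det(e,w)\neq0$, the planar lift of $\ell$ lies, apart from its endpoints, in one of the strips $0<\pm f<1/2$. These strips contain no lattice points.
- If $\det(e,w)=0$, the lift lies on the line $f=0$. This line contains no lattice points, because the trajectory covers a full period of it.

In both cases $\ell$ is freely homotopic in $\mathbb T\setminus\{0\}$ to a closed geodesic of class $w$. That geodesic is the cube of a loop, so its monodromy is trivial. This contradicts $z\ne1$. Hence no trajectory from $p$ of length at most $T$ meets the ball of radius $1/(10T)$ about $q$.

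**(b)** Since $n^2$ is even, there is a double cover $X\to\mathbb T$ branched exactly over the $n^2$ points of $\frac1n\mathbb Z^2/\mathbb Z^2$. It has genus $n^2/2+1$. Let $p$ lie over a point $\bar p$ of infinite order. For $1\le b\le n-1$, consider the $b^2$ solutions $\bar q\in\mathbb T$ of
$$(n-b)\bar p+b\bar q=0 .$$

If a segment with holonomy $v$ joins $\bar p$ to $\bar q$, its interior point $\xi=\bar p+\frac bnv$ satisfies
$$n\xi=n\bar p+b(\bar q-\bar p)=0 .$$
So every lift of the segment passes through a cone point, and every point over $\bar q$ is dark.

Each $\bar q$ has infinite order, so it has two preimages. A common solution for $b\ne b'$ would give $n(b-b')\bar p=0$, which is impossible. The number of dark points is therefore at least
$$2\sum_{b=1}^{n-1}b^2=\frac{n(n-1)(2n-1)}3 .\qquad∎$$

## References

- [ASZ] P. Apisa, R. M. Saavedra, C. Zhang, *Periodic points on the regular and double $n$-gon surfaces*, arXiv:2011.02668.
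- [AW] P. Apisa, A. Wright, *Marked points on translation surfaces*, Geom. Topol. 25 (2021).
- [BSW] M. Bainbridge, J. Smillie, B. Weiss, *Horocycle dynamics: new invariants and eigenform loci in the stratum $\mathcal H(1,1)$*, arXiv:1603.00808.
- [dWT] J. C. F. de Winter, G. W. Tokarsky, *Unilluminable rooms: minimal examples, classifications and exceptions*, arXiv:2611.13226.
- [EMa] A. Eskin, H. Masur, *Asymptotic formulas on flat surfaces*, Ergodic Theory Dynam. Systems 21 (2001).
- [EMi] A. Eskin, M. Mirzakhani, *Invariant and stationary measures for the $\mathrm{SL}(2,\mathbb R)$ action on moduli space*, Publ. Math. IHÉS 127 (2018).
- [EMM] A. Eskin, M. Mirzakhani, A. Mohammadi, *Isolation, equidistribution, and orbit closures for the $\mathrm{SL}(2,\mathbb R)$ action on moduli space*, Ann. of Math. 182 (2015).
- [F1] G. Forni, *Solutions of the cohomological equation for area-preserving flows on compact surfaces of higher genus*, Ann. of Math. 146 (1997).
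- [F2] G. Forni, *Deviation of ergodic averages for area-preserving flows on surfaces of higher genus*, Ann. of Math. 155 (2002).
- [G] S. Glasner, *Almost periodic sets and measures on the torus*, Israel J. Math. 32 (1979).
- [HST] P. Hubert, M. Schmoll, S. Troubetzkoy, *Modular fibers and illumination problems*, Int. Math. Res. Not. (2008); arXiv:math/0602394.
- [KMS] S. Kerckhoff, H. Masur, J. Smillie, *Ergodicity of billiard flows and quadratic differentials*, Ann. of Math. 124 (1986).
- [LMW] S. Lelièvre, T. Monteil, B. Weiss, *Everything is illuminated*, Geom. Topol. 20 (2016).
- [MT] H. Masur, S. Tabachnikov, *Rational billiards and flat structures*, Handbook of Dynamical Systems 1A (2002).
- [MW] Y. Minsky, B. Weiss, *Nondivergence of horocyclic flows on moduli space*, J. Reine Angew. Math. 552 (2002).
- [W] A. Wolecki, *Illumination in rational billiards*, arXiv:1905.09358.
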